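\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sign}{sign}

\title{Large Margin Does Not Imply Bounded Sign-Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sign-rank and margin are the two basic measures of how well a sign matrix can be represented by points and halfspaces. Linial, Mendelson, Schechtman and Shraibman asked whether a lower bound on the margin forces an upper bound on the sign-rank. We show that it does not: there are explicit sign matrices, with no missing entries, that have margin at least $1/9$ and arbitrarily large sign-rank. The proof rests on a Tverberg-type theorem resembling one of Dobbins, Holmsen and Lee. Given $d$ and $k$, for suitable $n$ and $m$, every map $\F_2^n\otimes\F_2^m\to\R^d$ sends some $k$ cosets of one subspace $v\otimes\F_2^m$, $v\ne0$, to sets whose convex hulls have a common point. As a corollary, there is a total communication problem with constant public-coin cost whose unbounded-error cost tends to infinity.
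\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A {\em sign matrix} is a matrix $S$ all of whose entries are $+1$ or $-1$. A {\em representation} of $S$ assigns a vector $a_r$ to each row and a vector $b_x$ to each column, in a common Euclidean space, so that
\[ S(r,x)\,\langle a_r,b_x\rangle>0\qquad\text{for all } r,x.\]
The {\em sign-rank} of $S$ is the least dimension of a representation. The {\em margin} of $S$ is the supremum of $\min_{r,x}|\langle a_r,b_x\rangle|$ over all representations by vectors of length at most $1$, in any dimension.

By random projection, an $N\times N$ sign matrix of margin $\gamma$ has sign-rank $O(\gamma^{-2}\log N)$. Linial, Mendelson, Schechtman and Shraibman \cite{lmss} asked whether the dependence on $N$ is needed: {\em Is the sign-rank of a sign matrix bounded by a function of its margin alone?}

\medskip

For {\em partial} matrices, where entries may be left undefined, Hatami, Hosseini and Meng \cite{hhm} gave a negative answer using the Borsuk--Ulam theorem. See \cite{bhhlt, fhv} for recent developments of their method. For total matrices the question has, to our knowledge, remained open. The limitations of the standard lower bound methods are studied in \cite{hhptz}. The main candidates for a negative answer were the Hamming distance matrices \cite{hhptz, hhm}, until G\"o\"os, Harms, Imbach and Sokolov \cite{ghis} proved that these have bounded sign-rank.

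\medskip

A lower bound on the sign-rank says that certain convex hulls are forced to meet, so it is a statement of Radon or Tverberg type. Another statement of this type is a theorem of Dobbins, Holmsen and Lee \cite{dhl}, which may be phrased as follows. Map the grid $[n]^m$ to $\R^d$, and for each coordinate consider the family of convex hulls of the $n$ slabs on which this coordinate is constant. If $k$ is a prime power and $n>(\frac dm+1)(k-1)$, then one of these $m$ families can be split into $k$ parts whose convex hulls have a common point. A single family can avoid this in dimension $n-1$, so the obstruction comes from the way the families cross each other.

\subsection{Main results}
Let $A=\F_2^n$. We call the elements of $A$ {\em letters} and the elements of $A^m$ {\em words}. For a nonzero $v\in A$, the {\em $v$-block} of a word $w$ is
\[ \{x\in A^m : x_j-w_j\in\{0,v\}\text{ for all } j\}.\]
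For each $v$, the $v$-blocks partition $A^m$. Let $S_{n,m}$ be the sign matrix with a row for every block $B$ and a column for every word $x$, whose entry is $+1$ if $x\in B$ and $-1$ otherwise.

\begin{theorem}\label{thm:margin}
Every matrix $S_{n,m}$ has margin at least $1/9$. For every $d$ there are $n$ and $m$ such that $S_{n,m}$ has sign-rank greater than $d$.
\end{theorem}

The second assertion comes from the following Tverberg-type theorem.

\begin{theorem}\label{thm:tverberg}
For all integers $d\ge1$ and $k\ge2$ there are $n$ and $m$ with the following property. For every map $f:A^m\to\R^d$ there are a nonzero $v\in A$ and distinct $v$-blocks $B_0,\dots,B_{k-1}$ such that
\[\conv f(B_0)\cap\dots\cap\conv f(B_{k-1})\ne\emptyset.\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:margin}]
In a representation of $S_{n,m}$ in $\R^d$, each row gives a linear functional that is positive on the vectors of its block and negative on the vectors of all other words. Distinct $v$-blocks then have disjoint convex hulls. For suitable $n$ and $m$, this contradicts Theorem \ref{thm:tverberg} with $k=2$.

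For the margin, we work with real functions of a uniformly random pair $(\lambda,\xi)\in\F_2^m\times A$, with inner product $\langle F,G\rangle=\mathbb E[FG]$. Write $\lambda x=\sum_j\lamb_jx_j\in A$. For a word $x$, and for the $v$-block $B$ of a word $w$, put
\[\Phi_x=(-1)^{\xi\cdot\lambda x},\qquad \Psi_B=(-1)^{\xi\cdot\lambda w}+(-1)^{\xi\cdot(\lambda w+v)}.\]
Then $\|\Phi_x\|=1$, $\|\Psi_B\|=\sqrt2$, and
\[\langle\Psi_B,\Phi_x\rangle=\Pr\nolimits_\lambda\big[\lambda(x-w)\in\{0,v\}\big].\]
This probability is $1$ if $x\in B$. Otherwise $\lambda\mapsto\lambda(x-w)$ induces a nonzero linear map to $A/\{0,v\}$, and the probability is at most $\frac12$. So the inner product of $(\Psi_B,-1)$ and $(\Phi_x,\frac34)$ has the correct sign and absolute value at least $\frac14$. These vectors have lengths $\sqrt3$ and $\frac54$, so the margin is at least $\frac1{5\sqrt3}>\frac19$.
\end{proof}

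\begin{remark}\label{rem:method}
Theorem \ref{thm:tverberg} is similar in form to the theorem of \cite{dhl}, whose proof also argues on the dual side. There, a missing Tverberg partition is traded for a separating functional by Sarkaria's tensor method. The functionals are chosen compatibly with permutations of the parts, and functionals from different families are played against each other at points the families share. Here we use the first of these steps as Observation \ref{obs:sarkaria}.

The topological step of \cite{dhl} does not carry over. Two distinct blocks share at most one word, so our families are far from having the colorful intersection property. We use Ramsey theory in place of connectivity and Volovikov's theorem, which is also why $k$ need not be a prime power.
\end{remark}

\begin{remark}\label{rem:basis}
It is essential that the directions $v$ are linearly dependent. View a word as an $n\times m$ matrix with rows $x^{(1)},\dots,x^{(n)}$. Take an injection $\eta:\F_2^m\to\mathbb Z$ and algebraically independent reals $\theta_1,\dots,\theta_n$, and let
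\[f(x)=\sum_i\eta(x^{(i)})\,(1,\theta_i)\in\R^2.\]
If $v$ is a standard basis vector, then $f$ sends the $v$-blocks into distinct parallel lines. So for these directions alone the conclusion of Theorem \ref{thm:tverberg} already fails in the plane, in keeping with \cite{ghis}. The obstruction we exploit is that in the affine plane over $\F_2$ the diagonals of a parallelogram are parallel, whereas over $\R$ they cross.
\end{remark}

\begin{remark}\label{rem:bounds}
Our values of $n$ and $m$ come from the Graham--Rothschild theorem, so the lower bound on the sign-rank grows extremely slowly with the size of the matrix. We do not know the true rate of growth. In particular, we do not know whether total $N\times N$ matrices of constant margin can have sign-rank $(\log N)^{\Omega(1)}$.
\end{remark}

\subsection{An application to communication complexity}
Paturi and Simon \cite{ps} showed that the private-coin {\em unbounded-error} communication cost of a sign matrix is the binary logarithm of its sign-rank, up to an additive constant. In the {\em rank-one problem} over $\F_2$, two players hold $n\times n$ matrices $X$ and $Y$ over $\F_2$ and must decide whether $X-Y$ has rank at most $1$. This total problem is a case of the matrix rank problem studied by Sherstov and Storozhenko \cite{ss}, and its public-coin bounded-error cost is known to be constant.

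\begin{corollary}\label{cor:rank}
The rank-one problem over $\F_2$ has constant public-coin bounded-error cost, while its unbounded-error cost tends to infinity with $n$.
\end{corollary}

\begin{proof}
We recall the protocol. The players use shared random matrices $P$ and $Q$, of sizes $2\times n$ and $n\times2$, and exchange $PXQ$ and $PYQ$. If $X-Y$ has rank at most $1$, then $P(X-Y)Q$ is singular. Otherwise it is invertible with probability at least $(3/8)^2$. A constant number of repetitions suffices.

For the lower bound, regard words as $n\times m$ matrices. A word $x$ lies in the $v$-block of $w$ exactly when the $n\times(m+1)$ matrix $(w\,|\,v)-(x\,|\,0)$ has rank at most $1$. After padding with zeros, every $S_{n,m}$ is therefore a submatrix of all sufficiently large instances of the problem, and Theorem \ref{thm:margin} applies.
\end{proof}

The proof of Theorem \ref{thm:tverberg} also gives the following stronger statement, which we derive in section \ref{sec:finish}.

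\begin{corollary}\label{cor:boolean}
For all $d$ and $t$ there are $n$ and $m$ such that $S_{n,m}$ is not an entrywise Boolean function of $t$ sign matrices of sign-rank at most $d$.
\end{corollary}

\begin{remark}
Fang, G\"o\"os, Harms and Hatami \cite{fghh} found constant-cost problems that cannot be solved with a bounded number of queries to $k$-Hamming distance. Their examples were then shown to have bounded sign-rank \cite{ghis}. Corollary \ref{cor:boolean} rules out a bounded number of queries to {\em any} problem of bounded sign-rank.

Ramsey theory has been used before to make reductions between constant-cost problems invariant \cite{fghh, fhhh}. We apply it to the orientations of a point configuration. Counting sign changes along a sequence with constant orientation is a standard device; see for instance \cite{bmp}.
\end{remark}

\section{Proof of Theorem \ref{thm:tverberg}}

Let $\Sigma$ be a finite alphabet. A {\em $p$-parameter word} of length $m$ is a word of length $m$ over $\Sigma\cup\{\ast_1,\dots,\ast_p\}$ in which every $\ast_i$ occurs, and the first occurrences come in the order $\ast_1,\dots,\ast_p$. If $W$ is an $L$-parameter word and $U$ has length $L$, then $W(U)$ is obtained from $W$ by replacing each $\ast_i$ with the $i$th symbol of $U$. Our main tool is the following

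\begin{theorem*}[Graham--Rothschild \cite{gr}]
Given $\Sigma$ and integers $0\le p\le L$ and $r\ge1$, there is an $m$ with the following property. For every $r$-coloring of the $p$-parameter words of length $m$, there is an $L$-parameter word $W$ of length $m$ such that the words $W(U)$, where $U$ ranges over the $p$-parameter words of length $L$, all have the same color.
\end{theorem*}

We use it to make the orientations of the points $f(x)$ depend on very little data. We then find blocks that are so close together that a hyperplane can pass between them only a few times. Sarkaria's criterion turns this into a common point.

\subsection{Patterns}
Regard a $\rho$-tuple of words of length $m$ as a $\rho\times m$ array. Its {\em pattern} is the list of its distinct non-constant columns, in order of first appearance. Thus the pattern does not change if we insert a constant column, or a column that has already appeared further to the left.

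\begin{lemma}\label{lem:pattern}
Given $\Sigma$ and integers $t,r,L$, there is an $m$ with the following property. For every $r$-coloring of the tuples of at most $t$ words in $\Sigma^m$, there is an $L$-parameter word $W$ of length $m$ such that, for $\rho\le t$ and $x^1,\dots,x^\rho\in\Sigma^L$, the color of $(W(x^1),\dots,W(x^\rho))$ depends only on $\rho$ and the pattern of $(x^1,\dots,x^\rho)$.
\end{lemma}

\begin{proof}
Let $U$ be a $p$-parameter word and let $\kappa$ be a list of $p$ distinct non-constant columns in $\Sigma^\rho$. Write $U[\kappa]$ for the $\rho$-tuple obtained by replacing $\ast_i$ with $\kappa_i$, and each letter with the corresponding constant column. Every tuple with pattern $\kappa$ has this form, and applying $W$ to each word of $U[\kappa]$ gives $W(U)[\kappa]$.

Color each $U$ of length $m$ by the function that sends $(\rho,\kappa)$ to the color of $U[\kappa]$. The number of these colors does not depend on $m$. Now apply the Graham--Rothschild theorem successively for $p=0,1,\dots,L$.
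\end{proof}

For a map $f:A^L\to\R^d$ and $1\le\rho\le d+1$, let
\[f_\rho(x)=\big(1,f(x)_1,\dots,f(x)_{\rho-1}\big)\in\R^\rho.\]
The {\em orientation} of a $\rho$-tuple $(x^1,\dots,x^\rho)$ is the sign of $\det(f_\rho(x^1),\dots,f_\rho(x^\rho))$. We call $f$ {\em generic} if every tuple of at most $d+1$ distinct words has nonzero orientation. Generic maps are dense among all maps. We call $f$ {\em canonical} if the orientation of a $\rho$-tuple depends only on $\rho$ and its pattern.

\subsection{The configuration}\label{sec:config}
Let $q=|A|$, let $M\ge(d+1)q$, and let $f:A^{Mq+1}\to\R^d$ be generic and canonical. Enumerate $A=\{a_1,\dots,a_q\}$. For a nonzero $v\in A$, an index $i\in[M]$ and a letter $c$, define the word $z_i^v(c)$ as follows. It consists of $M$ {\em segments} of length $q$, followed by the letter $c$. Its $i$th segment is
\[(a_1+v,\dots,a_q+v),\]
and every other segment is $(a_1,\dots,a_q)$. The words $z_i^v(c)$ and $z_{i'}^v(c')$ lie in the same $v$-block exactly when $c-c'\in\{0,v\}$.

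For $\rho\le d+1$ and $i_1<\dots<i_\rho$, consider the tuple
\begin{equation}\label{eq:tuple}
\big(z_{i_1}^v(c_1),\dots,z_{i_\rho}^v(c_\rho)\big).
\end{equation}
Its words are distinct. The segments other than $i_1,\dots,i_\rho$ contribute only constant columns, so its pattern does not depend on the indices. If $c_1=\dots=c_\rho$, then the pattern does not depend on this letter either, and we denote the orientation by $\varepsilon^v_\rho$. In general, we write the orientation of \eqref{eq:tuple} as
\[\varepsilon_\rho^v\cdot\sigma^v(c_1,\dots,c_\rho).\]
Thus $\sigma^v$ takes values $\pm1$, and $\sigma^v(c,\dots,c)=1$.

We say that a pair of letters $c,c'$ is {\em $(v,\rho)$-stable} if $\sigma^v(c_1,\dots,c_\rho)=1$ for all $c_1,\dots,c_\rho\in\{c,c'\}$. Every pair is $(v,1)$-stable. The heart of the proof is

\begin{lemma}\label{lem:stable}
For all $d\ge1$ and $k\ge2$ there is an $n$ with the following property. For every $M$ and $f$ as above, there are a nonzero $v\in A$ and letters $c_0,\dots,c_{k-1}$, distinct modulo $\{0,v\}$, such that the pair $c_0,c_j$ is $(v,d+1)$-stable for every $j\ge1$.
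\end{lemma}

Its proof occupies section \ref{sec:stable}. We first show how it implies the theorem.

\subsection{Sarkaria's criterion}
We need Sarkaria's tensor method \cite{sarkaria} in the dual form in which it is used in \cite{dhl}.

\begin{observation}\label{obs:sarkaria}
Suppose that nonempty compact convex sets $C_0,\dots,C_{k-1}\subset\R^d$ have no common point. Then there are affine functions $\psi_0,\dots,\psi_{k-1}$ on $\R^d$ such that $\psi_0+\dots+\psi_{k-1}=0$ and $\psi_j>0$ on $C_j$ for every $j$.
\end{observation}

To see this, take $u_0,\dots,u_{k-1}\in\R^{k-1}$ whose only linear dependence, up to scaling, is $\sum_j u_j=0$, and put $L_j(y)=(1,y)\otimes u_j$. If $0=\sum_j\alpha_jL_j(y_j)$ were a convex combination with $y_j\in C_j$, then the vectors $\alpha_j(1,y_j)$ would all be equal, and so would the points $y_j$. Hence $0\notin\conv\bigcup_jL_j(C_j)$, and some linear functional is positive on this hull. Its compositions with the maps $L_j$ are the required functions.

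\subsection{Using stable pairs to avoid hyperplanes}

\begin{lemma}\label{lem:segments}
For all $d\geq 1$, $k\geq 2$ and $M$ there are $n$ and $m$ with the following property. For every generic $f:A^m\to\R^d$ there are a nonzero $v\in A$, distinct $v$-blocks $B_0,\dots,B_{k-1}$, and words $x_{i,j}\in B_j$ for $i\in[M]$, such that for each $j\ge1$, no hyperplane meets more than $d$ of the $M$ line segments
\[\big[f(x_{i,0}),f(x_{i,j})\big],\qquad i\in[M].\]
\end{lemma}

\begin{proof}
Take $n$ from Lemma \ref{lem:stable}. By increasing $M$ we may assume $M\ge(d+1)q$. Take $m$ from Lemma \ref{lem:pattern} with $\Sigma=A$, $t=d+1$, $r=3$ and $L=Mq+1$, and color tuples by their orientation. We obtain a word $W$ for which $f\circ W$ is canonical. Since $x\mapsto W(x)$ is injective, $f\circ W$ is also generic. Moreover, two words lie in the same $v$-block if and only if their images under $W$ do.

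Apply Lemma \ref{lem:stable} to $f\circ W$ and put $x_{i,j}=W(z_i^v(c_j))$. For fixed $j$ these words lie in one $v$-block $B_j$, and the blocks $B_j$ are distinct.

Fix $j\ge1$ and choose a point $y_i$ on each of $d+1$ of the line segments. By multilinearity, the determinant of the vectors $(1,y_i)$ is a convex combination of the determinants obtained by choosing endpoints. By stability these are all nonzero and have the same sign. So the points $y_i$ do not lie on a hyperplane.
\end{proof}

\subsection{Finishing the proof}\label{sec:finish}
Take $n$ and $m$ from Lemma \ref{lem:segments} with $M=(k-1)d+1$, and suppose that $f$ is a counterexample to Theorem \ref{thm:tverberg}. By compactness, every sufficiently small perturbation of $f$ is also a counterexample, so we may assume that $f$ is generic. Let $B_j$ and $x_{i,j}$ be given by Lemma \ref{lem:segments}, and apply Observation \ref{obs:sarkaria} to the sets $C_j=\conv f(B_j)$.

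For each $i$, the function $\psi_0$ is positive at $f(x_{i,0})$. Since the functions sum to zero, there is a $j\ge1$ with
\[\psi_j(f(x_{i,0}))<0<\psi_j(f(x_{i,j})).\]
The same $j$ occurs for at least $d+1$ indices $i$. The zero set of $\psi_j$ is then a hyperplane that meets $d+1$ of the line segments, which is a contradiction. \qed

\begin{proof}[Proof of Corollary \ref{cor:boolean}]
Take $n$ and $m$ from Lemma \ref{lem:segments} in dimension $td$, with $k=2$ and $M=t^2d+1$. Suppose that $S_{n,m}$ is a Boolean function of $t$ matrices with representations in $\R^d$. Concatenating their column vectors gives a map $f:A^m\to\R^{td}$. For each block, there are $t$ linear functionals, nonzero at every $f(x)$, whose signs at $f(x)$ determine whether $x$ lies in that block. This persists under small perturbations, so we may assume that $f$ is generic.

Consider the $t$ functionals of the block $B_0$. For each $i$, one of them has opposite signs at $f(x_{i,0})$ and $f(x_{i,1})$. By Lemma \ref{lem:segments}, each functional does so for at most $td$ indices. Hence $M\le t^2d$, a contradiction.
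\end{proof}

\section{Proof of Lemma \ref{lem:stable}}\label{sec:stable}

We keep the notation of section \ref{sec:config}. The value of $n$ that we choose will satisfy $q\ge d+3$, so that $M\ge\rho(\rho+2)$ for all $\rho\le d+1$. For $2\le\rho\le d+1$ and $h\in[\rho]$, let
\[s^v_{\rho,h}(c,c')=\sigma^v(c,\dots,c,c',c,\dots,c),\]
where there are $\rho$ entries and $c'$ is the $h$th. The argument has two parts. We first fix a direction $v$ and find relations among these signs. We then compare the signs for different directions.

\subsection{The test functionals}
Fix $v$, and abbreviate $z_i=z_i^v$ and $\sigma=\sigma^v$. We will repeatedly use the following

\begin{observation}\label{obs:alternate}
Let $1\le\rho\le d+1$ and $i_0<\dots<i_\rho$. Suppose that $\sigma$ equals $1$ on every $\rho$-term subsequence of the letters $c_0,\dots,c_\rho$. Then no linear functional on $\R^\rho$ takes strictly alternating signs on the sequence
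\[f_\rho(z_{i_0}(c_0)),\dots,f_\rho(z_{i_\rho}(c_\rho)).\]
\end{observation}

This holds because the maximal minors of these $\rho+1$ vectors have the same sign. By Cramer's rule, the vectors satisfy a linear dependence whose coefficients strictly alternate in sign.

\medskip

Now fix $2\le\rho\le d+1$. The indices $j_h=h(\rho+2)$, for $1\le h\le\rho-1$, divide the rest of $[M]$ into $\rho$ intervals, which we call {\em gaps}. Each gap has at least $\rho+1$ elements. To a list of letters $b=(b_1,\dots,b_{\rho-1})$ we attach the linear functional
\[\psi_b(y)=\varepsilon_\rho^v\det\big(f_\rho(z_{j_1}(b_1)),\dots,f_\rho(z_{j_{\rho-1}}(b_{\rho-1})),\,y\big),\qquad y\in\R^\rho.\]
For a word $x$ we write $\psi_b(x)$ in place of $\psi_b(f_\rho(x))$. If $i$ lies in the $h$th gap, then moving the last vector to position $h$ gives
\begin{equation}\label{eq:test}
\sign\psi_b(z_i(a))=(-1)^{\rho-h}\,\sigma(b_1,\dots,b_{h-1},a,b_h,\dots,b_{\rho-1})
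\end{equation}
for every letter $a$.

The first lemma says that stability can be checked one entry at a time.

\begin{lemma}\label{lem:single}
If $s^v_{\rho,h}(c,c')=1$ for every $h\in[\rho]$, then the pair $c,c'$ is $(v,\rho)$-stable.
\end{lemma}

\begin{proof}
We may assume $c\ne c'$. We show that $\sigma(c_1,\dots,c_\rho)=1$ for $c_1,\dots,c_\rho\in\{c,c'\}$, by induction on the number of entries equal to $c'$. If there is at most one such entry, there is nothing to prove.

Otherwise, pick $h$ with $c_h=c'$, and let $b$ be the list obtained by deleting $c_h$. By \eqref{eq:test} and the induction hypothesis, $\psi_b(z_i(c))$ has sign $(-1)^{\rho-g}$ whenever $i$ lies in the $g$th gap. Suppose that $\sigma(c_1,\dots,c_\rho)=-1$. Then $\psi_b(z_i(c'))$ has sign $-(-1)^{\rho-h}$ for $i$ in the $h$th gap.

Choose three words $z_i(c),z_{i+1}(c'),z_{i+2}(c)$ with indices in the $h$th gap, and one word of the form $z_{i'}(c)$ from every other gap. The functional $\psi_b$ alternates in sign along these $\rho+2$ words. Only one of them ends in $c'$, so the first $\rho+1$ of them contradict Observation \ref{obs:alternate}.
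\end{proof}

Next we show that moving a word inside its block has no effect.

\begin{lemma}\label{lem:transport}
The sign $\sigma(c_1,\dots,c_\rho)$ does not change when $v$ is added to one of the entries. In particular,
\[s^v_{\rho,h}(c+v,c'+v)=s^v_{\rho,h}(c,c').\]
\end{lemma}

\begin{proof}
For every letter $c$, the column $(c,\dots,c,c+v,c,\dots,c)$, with $c+v$ in position $h$, occurs in segment $i_h$ of the tuple \eqref{eq:tuple}. Using it as the last column therefore gives the same pattern as using a constant last column. So $s^v_{\rho,h}(c,c+v)=1$ for all $h$, and by Lemma \ref{lem:single} the pair $c,c+v$ is $(v,\rho)$-stable.

Suppose that replacing $c_h=c$ by $c+v$ changes $\sigma(c_1,\dots,c_\rho)$, and let $b$ be the list of the other entries. By \eqref{eq:test}, the functional $\psi_b$ alternates in sign along
\[z_i(c),\ z_{i+1}(c+v),\ z_{i+2}(c),\ \dots\]
for $\rho+1$ consecutive indices in the $h$th gap. This contradicts Observation \ref{obs:alternate}.
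\end{proof}

The third lemma compares the two functionals obtained by exchanging the roles of two blocks.

\begin{lemma}\label{lem:swap}
If the pair $c,c'$ is $(v,\rho-1)$-stable, then for every $h\in[\rho]$ the signs $s^v_{\rho,h}(c,c')$ and $s^v_{\rho,h}(c',c)$ are not both negative.
\end{lemma}

\begin{proof}
Suppose that they are, and put
\[\psi=(-1)^{\rho-h}\psi_{(c,\dots,c)},\qquad\psi'=(-1)^{\rho-h}\psi_{(c',\dots,c')}.\]
By \eqref{eq:test}, every $i$ in the $h$th gap satisfies
\[\psi(z_i(c))>0>\psi(z_i(c'))\qquad\text{and}\qquad\psi'(z_i(c))<0<\psi'(z_i(c')).\]
The coefficient of the last coordinate of $y$ in $\psi_b(y)$ is
\[\varepsilon^v_\rho\det\big(f_{\rho-1}(z_{j_1}(b_1)),\dots,f_{\rho-1}(z_{j_{\rho-1}}(b_{\rho-1}))\big).\]
For every constant list $b$ it has sign $\varepsilon^v_\rho\varepsilon^v_{\rho-1}$. So there is a $\theta>0$ for which $\psi-\theta\psi'$ does not involve the last coordinate.

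We may thus regard $\psi-\theta\psi'$ as a functional on $\R^{\rho-1}$. Throughout the $h$th gap, it is positive at $f_{\rho-1}(z_i(c))$ and negative at $f_{\rho-1}(z_i(c'))$. Alternating between $c$ and $c'$ along $\rho$ indices of this gap contradicts Observation \ref{obs:alternate} in dimension $\rho-1$.
\end{proof}

\subsection{Comparing directions at a common word}
The configurations for different directions can be repositioned so that they all pass through the same words.

\begin{lemma}\label{lem:common}
Fix $2\le\rho\le d+1$ and $h\in[\rho]$. There are vectors $y(c')\in\R^\rho$, for $c'\in A$, with the following property. For every nonzero $v\in A$ and every $c\in A$, there is a linear functional $\psi$ on $\R^\rho$ such that
\[\sign\psi(y(c'))=s^v_{\rho,h}(c,c')\qquad\text{for all }c'\in A.\]
\end{lemma}

\begin{proof}
Let $u$ consist of $M$ copies of the segment $(a_1,\dots,a_q)$. Write $uc'$ for $u$ followed by the letter $c'$, and put $y(c')=f_\rho(uc')$.

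Given $v$, let $\kappa_1,\dots,\kappa_{\rho q}$ be the first $\rho q$ columns of the tuple $(z_1^v(c),\dots,z_\rho^v(c))$. All its other columns are constant. Recall that $\rho q\le M$. For each $j\le\rho q$, mark the position in the $j$th segment of $u$ whose letter equals the $h$th entry of $\kappa_j$. For $g\in[\rho]$, let $u^g$ be obtained from $u$ by writing the $g$th entry of $\kappa_j$ in the $j$th marked position, for every $j$. Then $u^h=u$.

The array $(u^1,\dots,u^\rho)$ has the columns $\kappa_1,\dots,\kappa_{\rho q}$ in the marked positions, in this order, and constant columns elsewhere. Hence
\[(u^1c,\dots,u^{h-1}c,\ uc',\ u^{h+1}c,\dots,u^\rho c)\]
has the same pattern as the tuple that defines $s^v_{\rho,h}(c,c')$. Since $f$ is canonical, we may take
\[\psi(y)=\varepsilon_\rho^v\det\big(f_\rho(u^1c),\dots,f_\rho(u^{h-1}c),\,y,\,f_\rho(u^{h+1}c),\dots,f_\rho(u^\rho c)\big).\qedhere\]
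\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stable}]
We apply Lemma \ref{lem:pattern} once more, this time to the letters, which we regard as words of length $n$ over $\F_2$. Color a triple of letters $(c,c',c'')$ with $c''\ne c$ by the table of signs
\[\big(s^{\,c+c''}_{\rho,h}(c,c')\big)_{2\le\rho\le d+1,\ h\in[\rho]},\]
and give all other tuples one further color. The number of colors depends only on $d$. Let $N=\max(d+2,k-1)$, and let $n$ be the length provided by Lemma \ref{lem:pattern} for this number of colors, with $\Sigma=\F_2$, $t=3$ and $L=N+2$. Then $n$ depends only on $d$ and $k$, and $q\ge2^{N+2}\ge d+3$, as promised.

The resulting parameter word is an injective affine map $W:\F_2^{N+2}\to A$. For $\alpha\in\F_2$ and $\beta,\gamma\in\F_2^N$, put
\[c(\alpha,\beta)=W(\alpha,\alpha+1,\beta),\qquad v(\gamma)=W(1,1,\gamma)+W(0).\]
Then $v(\gamma)\ne0$, and since $W$ is affine,
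\begin{equation}\label{eq:shift}
c(\alpha,\beta)+v(\gamma)=c(\alpha+1,\beta+\gamma).
\end{equation}

Let $e_j$ be the $j$th standard basis vector of $\F_2^N$, and consider the triple
\[(\alpha,\alpha+1,\beta),\qquad(\alpha,\alpha+1,\beta+e_j),\qquad(\alpha+1,\alpha,\beta+\gamma).\]
Its first two columns are $(\alpha,\alpha,\alpha+1)$ and $(\alpha+1,\alpha+1,\alpha)$. For $i\ne j$, the column $(\beta_i,\beta_i,\beta_i+\gamma_i)$ is constant or repeats one of these two. The remaining column is $(\beta_j,\beta_j+1,\beta_j+\gamma_j)$. So the pattern is determined by $\alpha$, $\beta_j$ and $\gamma_j$. Consequently, for each $\rho$ and $h$ there is a function $\tau:\F_2^3\to\{\pm1\}$ such that
\begin{equation}\label{eq:tau}
s^{v(\gamma)}_{\rho,h}\big(c(\alpha,\beta),\,c(\alpha,\beta+e_j)\big)=\tau(\alpha,\beta_j,\gamma_j)
\end{equation}
for all $\alpha,\beta,\gamma$ and $j$.

\medskip

We claim that $\tau$ is constant. Suppose first that $\tau(\alpha,b,0)\ne\tau(\alpha,b,1)$ for some $\alpha,b\in\F_2$. Take $\beta=(b,\dots,b)$ and let $\gamma$ range over $\F_2^N$. By \eqref{eq:tau} and Lemma \ref{lem:common}, linear functionals realize all $2^N$ sign vectors on the fixed vectors
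\[y\big(c(\alpha,\beta+e_j)\big)\in\R^\rho,\qquad j\in[N].\]
These vectors must then be linearly independent, which is impossible because $N>d+1\geq\rho$. So $\tau$ does not depend on its last argument, and we write it as $\tau(\alpha,b)$.

By Lemma \ref{lem:transport} and \eqref{eq:shift}, we also have
\[\tau(\alpha,\beta_j)=\tau(\alpha+1,\beta_j+\gamma_j).\]
Taking $\gamma_j=0$ and $\gamma_j=1$ proves the claim.

\medskip

Finally, let $v=v(0)$, $c_0=c(0,0)$, and $c_j=c(0,e_j)$ for $1\le j\le k-1$. These letters are distinct modulo $\{0,v\}$, by \eqref{eq:shift} and the injectivity of $W$. Since each $\tau$ is constant, \eqref{eq:tau} gives
\[s^v_{\rho,h}(c_0,c_j)=s^v_{\rho,h}(c_j,c_0)\]
for all $\rho$, $h$ and $j\geq 1$. The pair $c_0,c_j$ is $(v,1)$-stable. If it is $(v,\rho-1)$-stable, where $2\le\rho\le d+1$, then Lemma \ref{lem:swap} forces these two equal signs to be positive for every $h$, and Lemma \ref{lem:single} shows that the pair is $(v,\rho)$-stable. By induction, it is $(v,d+1)$-stable.
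\end{proof}

\end{document}
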